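\documentclass[11pt]{amsart}

\usepackage{amsfonts, amssymb}
\usepackage[margin=1.4in]{geometry}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Br}{\mathrm{Br}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}
\title[On Lang's conjecture for nonreal function fields]{On Lang's conjecture for function fields of varieties without real points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the theorem of Tsen and Lang, a field of transcendence degree $d$ over an algebraically closed field is $C_d$. Lang conjectured in 1953 that the same is true for a field of transcendence degree $d$ over a real closed field, provided that $-1$ is a sum of squares in it. We prove this conjecture for all $d$, for forms of all degrees and for systems of forms. In particular, the $u$-invariant of a nonreal function field in $d$ variables over $\Rr$ equals $2^d$, and every real Fano complete intersection without real points contains a geometrically rational curve. For formally real function fields we bound the $u$-invariant by $2^{d+1}$, which is twice the value conjectured by Pfister.
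\end{abstract}

\maketitle

\tableofcontents

\section{Introduction.}\label{intro}

A field $F$ is called $C_d$ if every homogeneous polynomial of degree $D\geq 1$ in more than $D^d$ variables over $F$ has a nontrivial zero. The basic examples come from the work of Tsen \cite{Tsen} and Lang \cite{Lang1}, with a complement by Nagata \cite{Nagata}: every field of transcendence degree $d$ over an algebraically closed field is $C_d$. To prove it, one looks for a zero whose coordinates are polynomials of bounded degree. This gives a system of homogeneous equations over the ground field with more unknowns than equations, and such a system has a nontrivial solution.

\medskip
Over a real closed field $R$ the last step fails, as a sum of squares shows. Indeed, a field which admits an ordering is not $C_d$ for any $d$. A field without orderings is called \emph{nonreal}; equivalently, $-1$ is a sum of squares in it. The function field of a smooth integral variety $X$ over $R$ is nonreal exactly when $X(R)=\emptyset$. Lang conjectured in \cite{Lang2} that orderings are the only obstruction, that is, that a nonreal field of transcendence degree $d$ over $R$ is $C_d$.

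\medskip
Lang proved the part of the conjecture which concerns forms of odd degree \cite{Lang2}. Here the classical argument survives, because systems of odd degree with more unknowns than equations have nontrivial zeros over $R$. In even degree, the results that we know of concern quadratic forms. The case $d=1$ is a theorem of Witt \cite{Witt} which predates the conjecture. Pfister \cite{Pfister1} treated, for all $d$, the forms that now carry his name. Benoist \cite{Benoist} settled the case of quadratic forms for $d=2$ and $R=\Rr$, as an application of his Hodge-theoretic solution of the period-index problem for real surfaces. To our knowledge, the conjecture has remained open for quadratic forms when $d\geq 3$, and for quartic forms already over the function field of the conic $u^2+v^2+w^2=0$. We refer to \cite{Benoist, Pfister3} for more of the history.

\medskip
In this paper we prove the conjecture in full.

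\bigskip

{\bf Theorem \ref{main}.}
Let $F$ be a nonreal field of transcendence degree at most $d$ over a real closed field. Let $f_1,\ldots,f_s$ be forms over $F$ of degrees $D_1,\ldots,D_s\geq 1$ in $n$ variables. If
$$
n>D_1^d+\cdots+D_s^d,
$$
then they have a common nontrivial zero in $F^n$. In particular, $F$ is $C_d$.

\bigskip

The proof is short and elementary. We describe it for one form $f$. As in the argument of Tsen and Lang, we view $f$ as a polynomial map between two large finite-dimensional $R$-vector spaces. Suppose that it has no nontrivial zero, and let $x$ be a point of the unit sphere where the length of $f(x)$ is minimal. Write
$$
f(x+th)=f(x)+t\,\ell(h)+t^2q(h)+\cdots .
$$
By the second derivative test, $q(h)$ has positive scalar product with $f(x)$ for every $h\neq 0$ with $\ell(h)=0$. The dimension count of Tsen and Lang, applied now to the \emph{linear} equation $\ell(h)=0$, provides such an $h$. However, $\ell$ and $q$ are a linear and a quadratic form over $F$, and not merely over $R$. If $\sum_j a_j^2=0$ is a nontrivial relation in $F$, then all the vectors $a_jh$ are killed by $\ell$, while $\sum_j q(a_jh)=0$. This is a contradiction.

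\medskip
The ingredients have classical relatives. Minimizing the modulus is Argand's proof of the fundamental theorem of algebra. The passage from $h$ to the $a_jh$ plays the role that multiplication by $\sqrt{-1}$ plays in the estimate of Morse indices by Andreotti and Frankel \cite{AF}. Conditions on the indices of linear combinations of Hessians are a standard tool for solving real equations, see for example Agrachev \cite{Agrachev}.

\medskip
For quadratic forms, Pfister \cite{Pfister2} extended the conjecture to fields which may have orderings. Let $u(F)$ be the supremum of the dimensions of anisotropic quadratic forms over $F$ which are torsion in the Witt ring, as defined by Elman and Lam \cite{EL}. Over a nonreal field all forms are torsion. Pfister's conjecture states that $u(F)\leq 2^d$ for every field $F$ of transcendence degree $d$ over a real closed field. It is known for $d=1$, and for $d=2$ over $\Rr$ by \cite{Benoist}. In general, Elman and Lam proved $u(F)<2^{d+2}$, and Becher \cite{Becher} improved this to $2^{d+2}-2d-6$ for $d\geq 2$. Theorem \ref{main} proves Pfister's conjecture for nonreal $F$. For formally real $F$ we do not reach the conjectured value, but we obtain the following.

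\bigskip

{\bf Theorem \ref{real}.}
Let $F$ be any field of transcendence degree at most $d$ over a real closed field. Then $u(F)\leq 2^{d+1}$.

\bigskip

Here is the plan of the paper.
In Section \ref{minimum}, we prove the second derivative test for homogeneous maps without zeros.
Section \ref{balanced} introduces balanced systems, for which this test leads to a contradiction, and shows that they obey an analog of the Tsen--Lang theorem.
In Section \ref{lang}, we deduce Theorem \ref{main}, check that it is sharp, and apply it to quadratic forms and Brauer groups.
Section \ref{curves} produces rational curves of explicitly bounded degree on real Fano complete intersections.
Section \ref{further} contains the proof of Theorem \ref{real} and an extension of both theorems to function fields over iterated Laurent series.
We close with some remaining questions in Section \ref{open}.

\section{Homogeneous maps without zeros.}\label{minimum}
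The purpose of this section is to record what happens to second order at a point where a homogeneous map without zeros is smallest.

\subsection{Notation.}
All fields have characteristic zero. Let $V$ and $W$ be finite-dimensional vector spaces over a field $K$. A map $\Phi:V\to W$ is called \emph{homogeneous of degree $D\geq 1$} if it is given in coordinates by forms of degree $D$. For $x,h\in V$ we define $\Phi_{}'(x;h)$ and $\Phi''(x;h)$ in $W$ by the expansion
\begin{equation}\label{taylor}
\Phi(x+th)\equiv\Phi(x)+t\,\Phi'(x;h)+t^2\,\Phi''(x;h) \pmod{t^3}.
\end{equation}
For fixed $x$, the map $h\mapsto\Phi'(x;h)$ is $K$-linear, and $\Phi''(x;ah)=a^2\Phi''(x;h)$ for $a\in K$.

\medskip
By a \emph{system} over $K$ we mean a collection $\Phi=(\Phi_1,\ldots,\Phi_s)$, with $s\geq 1$, of homogeneous maps $\Phi_i:V\to W_i$ of degrees $D_i\geq 1$. We call it \emph{isotropic} if there is a nonzero $x\in V$ with $\Phi_i(x)=0$ for all $i$, and \emph{anisotropic} otherwise.

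\subsection{The second derivative test.}
Let $R$ be a real closed field. We will use two facts about it. First, a polynomial attains its minimum on the unit sphere of $R^N$ for $N\geq 1$. Indeed, the image of a closed and bounded semialgebraic set under a continuous semialgebraic map is closed and bounded, see \cite[Theorem 2.5.8]{BCR}. Second, if a polynomial $p_1t+p_2t^2+\cdots$ without constant term is nonnegative on $R$, then $p_1=0$ and $p_2\geq 0$.

\begin{proposition}\label{test}
Let $\Phi$ be an anisotropic system over a real closed field $R$, with $V\neq 0$. Then there are a point $x\in V$ and linear functions $\lambda_i:W_i\to R$ such that
\begin{equation}\label{positive}
\sum_{i=1}^s\lambda_i\big(\Phi_i''(x;h)\big)>0
\end{equation}
for every nonzero $h\in V$ which satisfies $\Phi_i'(x;h)=0$ for all $i$.
\end{proposition}

\begin{proof}
We choose bases of $V$ and of the $W_i$ and denote the standard scalar products by $\langle\,,\rangle$. Put $D=D_1\cdots D_s$ and $e_i=D/D_i$. The polynomial
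$$
\Psi(v)=\sum_{i=1}^s\langle\Phi_i(v),\Phi_i(v)\rangle^{e_i}
$$
is homogeneous of degree $2D$, and it is positive for $v\neq 0$ because $\Phi$ is anisotropic. Let $x$ be a point where $\Psi$ attains its minimum on the unit sphere, and let $\mu=\Psi(x)>0$. Positive elements of $R$ are squares, so every nonzero vector is a multiple of a unit vector. Therefore
\begin{equation}\label{lower}
\Psi(v)\geq\mu\,\langle v,v\rangle^D\quad\text{for all }v\in V.
\end{equation}
We put $c_i=\langle\Phi_i(x),\Phi_i(x)\rangle$ and define, with the convention $0^0=1$,
$$
\lambda_i(y)=2e_i\,c_i^{e_i-1}\langle\Phi_i(x),y\rangle .
$$

\smallskip
Let $h\neq 0$ be such that $\Phi_i'(x;h)=0$ for all $i$. By \eqref{taylor},
$$
\langle\Phi_i(x+th),\Phi_i(x+th)\rangle\equiv c_i+2t^2\langle\Phi_i(x),\Phi_i''(x;h)\rangle\pmod{t^3}.
$$
Hence $\Psi(x+th)\equiv\mu+t^2\Lambda$ modulo $t^3$, where $\Lambda$ is the left hand side of \eqref{positive}. Consider the polynomial
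$$
P(t)=\Psi(x+th)-\mu\big(1+2t\langle x,h\rangle+t^2\langle h,h\rangle\big)^D.
$$
It vanishes at $t=0$ and is nonnegative on $R$ by \eqref{lower}. Its coefficient of $t$ is $-2D\mu\langle x,h\rangle$, so $\langle x,h\rangle=0$. Its coefficient of $t^2$ is then $\Lambda-D\mu\langle h,h\rangle$. We conclude that $\Lambda\geq D\mu\langle h,h\rangle>0$.
\end{proof}

\section{Balanced systems.}\label{balanced}
We now isolate a structure which is incompatible with \eqref{positive}. We then check that it survives the restriction of scalars used by Tsen and Lang.

\begin{definition}\label{defbal}
Let $\Phi$ be a system over $K$ and let $1\leq w\leq k$ be integers. A \emph{balancing of width $w$} for $\Phi$ is a finite-dimensional $K$-vector space $H$ together with linear maps $\alpha_1,\ldots,\alpha_k:H\to V$ which satisfy the following two conditions.
\begin{itemize}
\item[(a)] The intersection of the kernels of the $\alpha_j$ is zero.
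\item[(b)] Suppose that $x\in V$ and $h\in H$ satisfy $\Phi_i'(x;\alpha_jh)=0$ for all $i$ and all $j\leq w$. Then $\Phi_i'(x;\alpha_jh)=0$ for all $i$ and all $j\leq k$, and
$$
\sum_{j=1}^k\Phi_i''(x;\alpha_jh)=0\quad\text{for all }i.
$$
\end{itemize}
\end{definition}

The next example is the one needed for Theorem \ref{main}. Widths greater than one appear only in Section \ref{further}.

\begin{example}\label{scalars}
Let $K$ be nonreal, and choose $a_1,\ldots,a_k\in K$ with $a_1=1$ and $\sum_ja_j^2=0$. Then $H=V$ with the maps $\alpha_jh=a_jh$ is a balancing of width one for every system over $K$. Indeed, $\alpha_1$ is injective, $\Phi_i'(x;a_jh)=a_j\Phi_i'(x;h)$, and $\Phi_i''(x;a_jh)=a_j^2\Phi_i''(x;h)$.
\end{example}

\begin{definition}\label{defB}
Let $d\geq 0$ be an integer. We say that a field $K$ \emph{has property $B_d$} if a system over $K$ is isotropic whenever it admits a balancing $H$ of some width $w$ with
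\begin{equation}\label{count}
\dim H>w\sum_{i=1}^sD_i^d\,\dim W_i.
\end{equation}
\end{definition}

Unlike $C_d$, this property can hold for ordered fields.

\begin{proposition}\label{B0}
A real closed field has property $B_0$.
\end{proposition}

\begin{proof}
Let $\Phi$ have a balancing which satisfies \eqref{count} for $d=0$. Then $H\neq 0$, so $V\neq 0$ by (a). Suppose that $\Phi$ is anisotropic, and take $x$ and $\lambda_i$ from Proposition \ref{test}. The equations
$$
\Phi_i'(x;\alpha_jh)=0,\qquad 1\leq i\leq s,\quad 1\leq j\leq w,
$$
impose at most $w\sum_i\dim W_i$ linear conditions on $h\in H$. So they have a solution $h\neq 0$. By (b), we have $\Phi_i'(x;\alpha_jh)=0$ for all $i$ and $j$. Thus the number
$$
\Lambda_j=\sum_{i=1}^s\lambda_i\big(\Phi_i''(x;\alpha_jh)\big)
$$
is positive if $\alpha_jh\neq 0$, and it is zero if $\alpha_jh=0$. By (a), the first case occurs for some $j$. Hence $\sum_j\Lambda_j>0$. On the other hand, $\sum_j\Lambda_j=0$ by (b), a contradiction.
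\end{proof}

To pass to function fields we need the following standard fact about affine Hilbert functions.

\begin{lemma}\label{hilbert}
Let $L$ be an extension of $K$ of transcendence degree at most $d$, and let $y_1,\ldots,y_l\in L$. Let $A_m\subseteq L$ be the $K$-span of the monomials of degree at most $m$ in $y_1,\ldots,y_l$, and put $p(m)=\dim_KA_m$. Then there is an integer $e$ with $0\leq e\leq d$ such that for every $D\geq 1$
$$
\lim_{m\to\infty}\frac{p(Dm+1)}{p(m-1)}=D^e.
$$
\end{lemma}

\begin{proof}
For large $m$, the function $p(m)$ agrees with a nonzero polynomial whose degree $e$ is the Krull dimension of $K[y_1,\ldots,y_l]$, see \cite[Chapter 11]{Kemper}. This dimension is the transcendence degree of $K(y_1,\ldots,y_l)$ over $K$.
\end{proof}

\begin{proposition}\label{ascent}
Suppose that $K$ has property $B_c$, and let $L$ be an extension of $K$ of transcendence degree at most $d$. Then $L$ has property $B_{c+d}$.
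\end{proposition}

\begin{proof}
Let $\Phi$ be a system over $L$ with a balancing of width $w$. After a choice of bases we have $V=L^n$, $W_i=L^{r_i}$ and $H=L^b$. We assume that
\begin{equation}\label{assume}
b>w\sum_{i=1}^sD_i^{c+d}\,r_i.
\end{equation}
Let $y_1,\ldots,y_l$ be the list of all coefficients of the $\Phi_i$ and all matrix entries of the $\alpha_j$. Define $A_m$ and $p(m)$ as in Lemma \ref{hilbert}. For $m\geq 1$ consider the finite-dimensional $K$-vector spaces
$$
\widetilde V=(A_m)^{\oplus n},\qquad \widetilde W_i=(A_{D_im+1})^{\oplus r_i},\qquad \widetilde H=(A_{m-1})^{\oplus b}.
$$
We have $A_mA_{m'}\subseteq A_{m+m'}$, and all coefficients lie in $A_1$. Therefore $\Phi_i(\widetilde V)\subseteq\widetilde W_i$ and $\alpha_j(\widetilde H)\subseteq\widetilde V$.

\smallskip
By expanding in a $K$-basis of $\widetilde V$, we see that the restriction $\widetilde\Phi_i:\widetilde V\to\widetilde W_i$ is a homogeneous map of degree $D_i$ over $K$. Its expansion \eqref{taylor} is the restriction of the expansion of $\Phi_i$. Conditions (a) and (b) thus remain true after restriction, so $\widetilde H$ is a balancing of width $w$ for the system $\widetilde\Phi$ over $K$.

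\smallskip
By \eqref{assume} and Lemma \ref{hilbert}, for large $m$ there holds
$$
\dim_K\widetilde H=b\,p(m-1)>w\sum_{i=1}^sD_i^c\,r_i\,p(D_im+1)=w\sum_{i=1}^sD_i^c\dim_K\widetilde W_i.
$$
Since $K$ has property $B_c$, the system $\widetilde\Phi$ has a nontrivial zero in $\widetilde V\subseteq V$. This is a nontrivial zero of $\Phi$.
\end{proof}

\begin{corollary}\label{Bd}
Every field of transcendence degree at most $d$ over a real closed field has property $B_d$.
\end{corollary}

\begin{proof}
Combine Propositions \ref{B0} and \ref{ascent}.
\end{proof}

\section{Proof of Lang's conjecture.}\label{lang}
In this section, we put the pieces together and draw the first consequences.

\begin{theorem}\label{main}
Let $F$ be a nonreal field of transcendence degree at most $d$ over a real closed field. Let $f_1,\ldots,f_s$ be forms over $F$ of degrees $D_1,\ldots,D_s\geq 1$ in $n$ variables. If
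$$
n>D_1^d+\cdots+D_s^d,
$$
then they have a common nontrivial zero in $F^n$. In particular, $F$ is $C_d$.
\end{theorem}

\begin{proof}
The forms define a system over $F$ with $V=F^n$ and $W_i=F$. By Example \ref{scalars}, it has a balancing of width one and dimension $n$. The hypothesis on $n$ is then the inequality \eqref{count}. By Corollary \ref{Bd}, the system is isotropic.
\end{proof}

\begin{remark}\label{sharp}
The bound is sharp for every finitely generated $F$ of transcendence degree exactly $d$, by the usual example. Choose regular parameters $t_1,\ldots,t_d$ at a smooth closed point of a model of $F$. They define a valuation $F^*\to\Zz^d$, for the lexicographic order, which sends $t_1,\ldots,t_d$ to the standard basis. The form
$$
\sum_{\varepsilon\in\{0,\ldots,D-1\}^d}t_1^{\varepsilon_1}\cdots t_d^{\varepsilon_d}\,x_\varepsilon^D
$$
in $D^d$ variables is anisotropic, since its nonzero terms have distinct valuations. For several degrees, one takes such forms in disjoint sets of variables.
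\end{remark}

The case of one quadratic form gives the following.

\begin{corollary}\label{uinv}
Let $X$ be a smooth integral variety of dimension $d$ over a real closed field $R$, with $X(R)=\emptyset$. Then $u(R(X))=2^d$.
\end{corollary}

For $R=\Rr$, the next statement is due to Benoist \cite{Benoist}, who deduced from it the case $d=2$ of Corollary \ref{uinv}. We argue in the opposite direction, which allows any real closed ground field.

\begin{corollary}\label{perind}
Let $F$ be a finitely generated nonreal field of transcendence degree two over a real closed field $R$. Then the index of every class in $\Br(F)$ equals its period.
\end{corollary}

\begin{proof}
By primary decomposition, we may assume that the period of the class $\beta$ is odd or is a power of two. In the first case the index is odd as well, so neither number changes when we pass to $F(\sqrt{-1})$. This is the function field of a surface over an algebraically closed field, and there the period equals the index by de Jong's theorem \cite{deJong}.

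\smallskip
By Theorem \ref{main}, quadratic forms of dimension six over $F$ are isotropic. By Albert's theorem \cite[Chapter III]{Lam}, a tensor product of two quaternion algebras over $F$ is therefore Brauer equivalent to a quaternion algebra. By Merkurjev's theorem \cite{Merkurjev}, quaternion algebras generate the $2$-torsion of $\Br(F)$. So every $2$-torsion class is split by an extension of degree at most two. If $\beta$ has period $2^e$ with $e\geq 1$, choose such an extension $F'$ which splits $2^{e-1}\beta$. The field $F'$ satisfies the same hypotheses as $F$, and the period of $\beta$ over $F'$ divides $2^{e-1}$. By induction on $e$, the index of $\beta$ divides $2^e$.
\end{proof}

\section{Rational curves on real complete intersections.}\label{curves}
Koll\'ar has asked whether every rationally connected real variety of positive dimension contains a geometrically rational curve, see \cite{AK, BW}. The difficult case is that of varieties without real points. Theorem \ref{main}, applied to the function field of a conic without real points, gives a positive answer for Fano complete intersections. In this section we run the argument directly, because this also bounds the degree of the curve.

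\medskip
Let $R$ be real closed and let $\Gamma\subset\Pp^2_R$ be the conic $u^2+v^2+w^2=0$. Its homogeneous coordinate ring $S=\bigoplus_mS_m$ is a domain, and $\dim_RS_m=2m+1$.

\begin{proposition}\label{conic}
Let $X\subset\Pp^{n-1}_R$ be defined by forms $f_1,\ldots,f_s$ of degrees $D_i\geq 1$. Assume that $\iota=n-\sum_iD_i$ is positive and that $X(R)=\emptyset$. Let $m$ be an integer with $2m\iota>n-s$. Then there is a nonconstant morphism $\Gamma\to X$ over $R$ whose image has degree at most $2m$.
\end{proposition}

\begin{proof}
We have $n>s$, so $m\geq 1$. The $f_i$ define a system over $R$ with $V=S_m^{\oplus n}$ and $W_i=S_{D_im}$. Suppose that it is anisotropic, and take $x$ and $\lambda_i$ from Proposition \ref{test}. For $h\in S_{m-1}^{\oplus n}$, the element
$$
\ell_i(h)=\sum_{\nu=1}^n\frac{\partial f_i}{\partial x_\nu}(x)\,h_\nu
$$
lies in $S_{D_im-1}$. Since
$$
n(2m-1)-\sum_{i=1}^s(2D_im-1)=2m\iota-(n-s)>0,
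$$
there is an $h\neq 0$ with $\ell_i(h)=0$ for all $i$. The three vectors $uh$, $vh$, $wh$ of $V$ are nonzero and are killed by all the $f_i'(x;\cdot)$. So each of them satisfies \eqref{positive}. However, $f_i''(x;\cdot)$ is given by a quadratic form with coefficients in $S$, and $u^2+v^2+w^2=0$ in $S$. Hence
$$
f_i''(x;uh)+f_i''(x;vh)+f_i''(x;wh)=0
$$
for all $i$, which is a contradiction.

\smallskip
Thus the $f_i$ have a common nontrivial zero in $S_m^{\oplus n}$. It defines a rational map from $\Gamma$ to $X$, which extends to a morphism. The pullback of $\mathcal O(1)$ under this morphism has degree at most $2m$. Since $\Gamma$ is geometrically integral, a constant morphism would give a point of $X(R)$. So the morphism is not constant.
\end{proof}

\begin{example}
A real quartic threefold without real points contains a geometrically rational curve of degree at most six defined over $\Rr$. A real quartic hypersurface of dimension at least six without real points contains a conic defined over $\Rr$.
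\end{example}

\section{Formally real fields and Laurent series.}\label{further}
Property $B_d$ has two more uses. It applies to fields with orderings, and it can be expressed in the first order language of fields.

\subsection{Torsion quadratic forms.}
For a quadratic form $q$, we denote by $k\times q$ the orthogonal sum of $k$ copies of $q$.

\begin{proposition}\label{wittindex}
Let $F$ have property $B_d$ and let $q$ be a quadratic form over $F$. Suppose that for some $k\geq 1$ the form $k\times q$ vanishes on a subspace of dimension greater than $2^dk$. Then $q$ is isotropic. In particular, $u(F)\leq 2^{d+1}$.
\end{proposition}

\begin{proof}
Let $V$ be the underlying space of $q$, let $H\subseteq V^{\oplus k}$ be the given subspace, and let $\alpha_j:H\to V$ be the projections. Their kernels intersect in zero. We have $q''(x;h)=q(h)$, so for all $x\in V$ and $h\in H$
$$
\sum_{j=1}^kq''(x;\alpha_jh)=\sum_{j=1}^kq(\alpha_jh)=0.
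$$
Thus $H$ is a balancing of width $k$, and it satisfies \eqref{count}. So $q$ is isotropic.

\smallskip
If $q$ is a nondegenerate torsion form of dimension $n$, then $k\times q$ is hyperbolic for some $k\geq 1$. It then vanishes on a subspace of dimension $kn/2$, which exceeds $2^dk$ as soon as $n>2^{d+1}$.
\end{proof}

\begin{theorem}\label{real}
Let $F$ be any field of transcendence degree at most $d$ over a real closed field. Then $u(F)\leq 2^{d+1}$.
\end{theorem}

\begin{proof}
Combine Corollary \ref{Bd} and Proposition \ref{wittindex}.
\end{proof}

For instance, for formally real function fields in three and four variables, this lowers the bounds $20$ and $50$ of \cite{Becher} to $16$ and $32$.

\subsection{Function fields over iterated Laurent series.}
We will use the theorem of Ax, Kochen and Ershov in the following form, see \cite{vdD}. Two henselian valued fields of residue characteristic zero with isomorphic residue fields and isomorphic ordered value groups are elementarily equivalent.

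\begin{theorem}\label{laurent}
Let $R$ be real closed and let $F$ be a field of transcendence degree at most $d$ over $K=R((t_1))\cdots((t_c))$. Then $u(F)\leq 2^{c+d+1}$. If $F$ is nonreal, then it is $C_{c+d}$.
\end{theorem}

\begin{proof}
The field $K$ carries a henselian valuation with residue field $R$ and value group $\Zz^c$, ordered lexicographically. Let $K_0$ be the henselization of $R(t_1,\ldots,t_c)$ for the restriction of this valuation. It has the same residue field and value group as $K$, so the two fields are elementarily equivalent. As $K_0$ has transcendence degree $c$ over $R$, it has property $B_c$ by Corollary \ref{Bd}.

\smallskip
Fix the integers $s$, $k$, $w$, $D_i$ and the dimensions of $V$, $W_i$ and $H$. A system together with maps $\alpha_j$ is then described by finitely many coefficients. Conditions (a) and (b) of Definition \ref{defbal} are first order conditions on these coefficients, and so is isotropy. Hence $B_c$ is a collection of first order sentences, and $K$ has property $B_c$.

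\smallskip
By Proposition \ref{ascent}, the field $F$ has property $B_{c+d}$. The two claims now follow from Proposition \ref{wittindex} and Example \ref{scalars}.
\end{proof}

\section{Comments and open questions.}\label{open}
We end with the limits of the method.

\medskip
Pfister's conjecture for formally real fields is not settled by this paper. The source of the factor two in Theorem \ref{real} is easy to locate. Over a nonreal field, the relation $\sum_jq(h_j)=0$ can be realized by vectors $h_j$ which are proportional over $F$. They all become orthogonal to the minimum point $x$ at the cost of one linear equation. For an anisotropic form over a formally real field this is impossible, and we impose one equation for each $h_j$.

\medskip
The factor cannot be removed by an argument which uses only the signatures of the resulting real quadrics. For example, the Hopf map
$$
\Cc^2\to\Rr\oplus\Cc,\qquad (z_1,z_2)\mapsto\big(|z_1|^2-|z_2|^2,\ z_1\overline{z_2}\big)
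$$
is an anisotropic system of three quadratic forms in four real variables, and every linear combination of these forms has signature zero.

\medskip
It is expected that smooth projective rationally connected varieties over $C_1$ fields of characteristic zero have rational points. In view of Theorem \ref{main}, this would apply to the function field of $\Gamma$ and would answer Koll\'ar's question in general. The proof of Proposition \ref{conic} relies on the equations of $X$ in projective space, and we do not know an intrinsic substitute for the function $\Psi$. It may be relevant that for a smooth complete intersection the inequality $2m\iota>n-s$ says that curves of degree $2m$ have anticanonical degree greater than $\dim X+1$. This is the threshold in Mori's bend and break.

\end{document}
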